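\documentclass[11pt]{article}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{problem}[lemma]{Problem}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T^2}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rear}{\mathcal R}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\title{Casimirs and generic trajectories in 2D hydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

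\begin{document}
\maketitle

\begin{abstract}
We prove that Casimirs are the only obstruction to topological mixing for the 2D Euler equation on the flat torus, when vorticities are compared in the $L^1$ norm: arbitrary neighborhoods of two vorticities with the same distribution are joined by a smooth unforced solution. As a consequence, the trajectory of a generic integrable vorticity is dense in the closure of its coadjoint orbit. In particular it is not precompact, which proves the $L^1$ version of \v Sver\'ak's conjecture. We also state several open questions for stronger norms.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sect:intro}

In Arnold's geometric picture of hydrodynamics \cite{Arn}, an ideal fluid moves along a coadjoint orbit of the group of volume-preserving diffeomorphisms. On a surface this means that the vorticity at any time is obtained from the initial one by an area-preserving change of coordinates. The invariants of generic orbits, or Casimirs, were classified by Izosimov, Khesin, and Mousavi \cite{IKM, IK}. That classification tells us where a fluid cannot go. It leaves open how much of its orbit a fluid does visit.

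The statistical theories of Miller \cite{Mil} and of Robert and Sommeria \cite{RS} postulate that nothing but the known conservation laws restricts the motion. A much weaker assertion is \v Sver\'ak's conjecture \cite{Sv}: the trajectory of a generic bounded vorticity is not precompact in $L^2$, so that a part of the enstrophy is lost as $t\to\infty$. It is accompanied by Shnirelman's conjecture \cite{Shn13} that weak limit points of any trajectory do have precompact trajectories. These statements have been established only near certain shear flows in very high regularity, starting with \cite{BM}, and in an analogous form for scale-invariant solutions \cite{EMS}; see the surveys \cite{DE, Elg}. Generic growth of derivatives of the vorticity is known \cite{DEJ, AS}, but it does not imply a loss of compactness. In smooth topologies the Euler flow is known not to be transitive \cite{Nad, KKP, Kh}.

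\medskip

In this paper we determine what a generic fluid visits on the flat torus $\T=\R^2/\Z^2$, with vorticities compared in the $L^1$ norm. We write the {\it Euler equation} in the vorticity form
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=K*\omega,
\end{equation}
where $K*\omega$ is the divergence-free field with zero mean and curl $\omega$. Smooth initial data give smooth solutions for all times. Let $X$ be the space of functions in $L^1(\T)$ with zero mean. For $\omega\in X$ let $\Rear(\omega)$ be the set of its {\it rearrangements}, i.e., of functions with the same distribution. This set is the closure in $X$ of the coadjoint orbit of $\omega$. For bounded $\omega$ it is the common level set of the enstrophies $\int\omega^k$, $k=1,2,\dots$

\medskip

{\bf Theorem A (= Theorem \ref{thm:mixing}).}
{\it Let $\omega_0\in X$, $\omega_1\in\Rear(\omega_0)$, and $\eps>0$. For every sufficiently large $T$ there is a smooth solution of the Euler equation with
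$$
\|\omega(0)-\omega_0\|_{L^1}<\eps,\qquad \|\omega(T)-\omega_1\|_{L^1}<\eps .
$$}

\begin{example}\label{ex:intro}
The vorticities $\sin 2\pi x_2$ and $\sin 2\pi n x_2$ have the same distribution. The first one belongs to the lowest eigenspace of the Laplacian, which is stable in $L^2$ by Arnold's energy-Casimir argument. Nevertheless, after a smooth perturbation which is arbitrarily small in $L^1$, the fluid carries it as close to the second one as we wish. The reverse passage also occurs, so a finely mixed vorticity can unmix.
\end{example}

Recall that a subset of $X$ is residual if it contains a countable intersection of open dense sets.

\medskip

{\bf Theorem B (= Theorem \ref{thm:generic}).}
{\it For every $\omega_0$ in a residual subset of $X$, smooth solutions whose initial data tend to $\omega_0$ converge to a global solution $\omega(t)$, which does not depend on the approximation. The set of limit points of $\omega(t)$ as $t\to+\infty$ is all of $\Rear(\omega_0)$. In particular, this trajectory is not precompact in $L^1$.}

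\medskip

Thus in the phase space $X$ \v Sver\'ak's conjecture is true, while Shnirelman's conjecture is false, since a generic $\omega_0$ is a limit point of its own trajectory. Theorem A also implies that every $L^1$-continuous first integral is a Casimir, and that the image of the hydrodynamical exponential map is dense in the group of area-preserving diffeomorphisms with respect to convergence in measure, see Section \ref{sect:generic}.

\begin{remark}\label{rem:norm}
The choice of the norm is essential. The $L^1$ norm controls the distribution of vorticity, and it is a classical norm for both stability \cite{MP85} and existence \cite{BBC} theory. It does not control the energy: a generic element of $X$ has infinite energy, and our perturbations, although smooth and small in $L^1$, have very large energy. For $p>1$ the energy is continuous on $L^p$, so Theorem A is false there, as Example \ref{ex:intro} shows. The conjectures of \v Sver\'ak and Shnirelman in their original form, for bounded vorticities, are not settled here.
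\end{remark}

The proof has two independent parts. In Section \ref{sect:join} we allow a small external force, restricted so that the vorticity remains almost frozen into the flow over the whole time interval. With such a force we remove the energy of the fluid, turn it into a shear flow one thin strip at a time, and sort the layers of this shear flow. In Section \ref{sect:shadow} we show that the force can be replaced by a perturbation of the initial data, whose size does not depend on the length of the interval. The perturbation consists of many weak vortices and one tiny, very fast dipole. The dipole flies from vortex to vortex along a prescribed itinerary and delivers the required momentum to each of them. The whole itinerary is encoded in its initial direction.

\medskip

The closest earlier result is Shnirelman's theorem \cite{Shn99} that shear flows with equal energy and momentum can be transformed into one another by an arbitrarily small external force. There the size is measured in the energy norm, and Casimirs are not preserved. Dorsz and Glass \cite{DG} control a system of point vortices by one additional vortex, whose fast motion is prescribed from outside. Bru\`e, Colombo, and Kumar \cite{BCK} use fast dipoles to carry momentum in a convex integration scheme for weak solutions. We borrow the idea of a single fast carrier from these two papers; in our setting it has to move freely, as a part of a smooth solution. Concentrated perturbations which are small in $L^1$ but change the energy were used by Dolce and Drivas \cite{DD} to rule out relaxation to shear flows. The last section contains examples and open questions.

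\section{The Euler equation and its pseudo-trajectories}\label{sect:euler}

\subsection{Vorticity and closures of coadjoint orbits}

We identify plane vectors with complex numbers, $x=x_1+ix_2$, and denote the Euclidean product by a dot. The norm in $L^p$ is $\|\cdot\|_p$. Let $G$ be the Green function of the torus, $-\Delta G=\delta_0-1$, $\int G=0$. Then $K=-i\nabla G$. This kernel is odd, $K*1=0$, and near the origin $K$ differs by a smooth field from
$$
K_0(x)=\frac{ix}{2\pi|x|^2}=\frac{i}{2\pi\bar x}.
$$
We use the standard estimates $\|K*f\|_1\le C\|f\|_1$ and $\|K*f\|_\infty\le C\|f\|_4$, and the fact that for bounded $f$ the field $K*f$ has modulus of continuity $C\|f\|_\infty\, r\log(1/r)$. Let $\Pi f=\int f$ be the mean, let $\mathcal G=(-\Delta+\Pi)^{-1}$, and put $\|f\|_{H^{-1}}^2=\int f\,\mathcal Gf$. The energy of a vorticity $\omega$ is $E(\omega)=\frac12\|\omega\|^2_{H^{-1}}$.

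Denote by $f^*$ the non-increasing rearrangement of $f$, and recall that $\|f^*-g^*\|_1\le\|f-g\|_1$. The following fact is well known, cf.\ \cite{BG}.

\begin{lemma}\label{lem:rearr}
Let $S$ be the torus or an open horizontal strip in it, $f,g\in L^1(S)$, and $\eta>0$. There is a diffeomorphism $\phi$, generated by a smooth time-dependent stream function with compact support in $S$, such that
$\|f\circ\phi^{-1}-g\|_{L^1(S)}\le\|f^*-g^*\|_1+\eta$.
\end{lemma}

\begin{proof}
We may assume that $f$ and $g$ are constant on the cells of a rectangular grid. The permutation of cells which matches their values monotonically achieves the distance $\|f^*-g^*\|_1$. It is a product of transpositions of adjacent cells. Each transposition is realized, outside a set of arbitrarily small area, by a half-turn along nested centrally symmetric curves in the union of the two cells.
\end{proof}

In particular, $\Rear(\omega)$ is the closure of the orbit of $\omega$ under area-preserving diffeomorphisms.

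\subsection{Pseudo-trajectories}

\begin{definition}\label{def:pseudo}
Let $\Omega(t,x)$, $0\le t\le T$, be a continuous path of smooth functions with zero mean, piecewise smooth in $t$. Put $v=K*\Omega$ and $D_t=\partial_t+v\cdot\nabla$. The {\it frozen vorticity} $\theta$ of the path is the solution of $D_t\theta=0$, $\theta(0)=\Omega(0)$. The path is a {\it $\delta$-pseudo-trajectory} if for all $t$
$$
\|D_t\Omega(t)\|_1\le\delta\qquad\text{and}\qquad\|\Omega(t)-\theta(t)\|_1\le\delta .
$$
\end{definition}

The first condition says that the external force is small. The second one says that the violation of Kelvin's law does not accumulate.

\begin{remark}\label{rem:operations}
A $\delta_1$-pseudo-trajectory followed by a $\delta_2$-pseudo-trajectory is a $(\delta_1+\delta_2)$-pseudo-trajectory. If the first one ends with $\Omega=\theta$, the sum can be replaced by the maximum. If $\Omega$ is a $\delta$-pseudo-trajectory, then the reversed path $-\Omega(T-t)$ is a $2\delta$-pseudo-trajectory. So is the path obtained by mollifying $\Omega$ in $t$ in sufficiently small neighborhoods of its corners.
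\end{remark}

The main results follow from the next two theorems, in which $C$ is an absolute constant.

\begin{theorem}\label{thm:join}
Let $\delta>0$, and let $\omega_0,\omega_1\in X$ be smooth functions with $\|\omega_0^*-\omega_1^*\|_1\le\delta$. For every sufficiently large $T$ there is a $C\delta$-pseudo-trajectory on $[0,T]$ from $\omega_0$ to $\omega_1$.
\end{theorem}

\begin{theorem}\label{thm:shadow}
Let $\Omega$ be a $\delta$-pseudo-trajectory on $[0,T]$, where $0<\delta\le1$. There is a smooth solution $\omega$ of the Euler equation such that $\|\omega(t)-\Omega(t)\|_1\le C\sqrt\delta$ for all $t\in[0,T]$.
\end{theorem}

Note that the last bound depends neither on $T$ nor on the size or regularity of $\Omega$.

\section{Pseudo-trajectories between rearrangements}\label{sect:join}

\subsection{Removing the energy}

We first lower the energy within a coadjoint orbit, in the spirit of \cite{VCY}. To avoid stopping at a steady flow we use the second variation.

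\begin{lemma}\label{lem:cool}
Let $\omega_0\in X$ be smooth and $\delta,\eta>0$. There is a $\delta$-pseudo-trajectory which starts at $\omega_0$ and ends with $\Omega=\theta$ and $\|\theta\|_{H^{-1}}\le\eta$.
\end{lemma}

\begin{proof}
Call a function accessible if it is the final state of a $\delta$-pseudo-trajectory which starts at $\omega_0$ and ends with $\Omega=\theta$. Accessible functions are bounded by $A=\|\omega_0\|_\infty$. Take a sequence of them which minimizes $E$. A subsequence $\theta_n$ converges weakly in $L^2$, and hence in $H^{-1}$, to a function $\sigma$ with $|\sigma|\le A$. We have to show that $\sigma=0$. Assume the contrary.

Let $w$ be a smooth divergence-free field with zero mean, and let $h$ be a smooth function of time, $|h|\le1$. Consider the equation
\begin{equation}\label{controlled}
\partial_t\theta+(K*\theta+hw)\cdot\nabla\theta=0 .
\end{equation}
Yudovich's theory \cite{Yud, MB} applies to it without change. Bounded data give unique global solutions, and smooth data give smooth ones. The $H^{-1}$ distance $y$ between two solutions bounded by $A$, with controls $h_1$ and $h_2$, satisfies
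\begin{equation}\label{yud}
\dot y\le C'y\,(1+|\log y|)+C'|h_1-h_2|,\qquad C'=C'(A,w).
\end{equation}
Along solutions $\dot E=hF(\theta)$, where
$$
F(\theta)=\int\theta\,w\cdot\nabla\psi=\int\nabla\psi\cdot(\nabla w)\nabla\psi,\qquad\psi=G*\theta .
$$
The second expression shows that $F$ is a continuous quadratic form on $H^{-1}$. Put
$$
Q=dF(\sigma)[-\dv(\sigma w)]=\int\sigma\,(w\cdot\nabla)^2(G*\sigma)+\|\dv(\sigma w)\|_{H^{-1}}^2 .
$$
Take $w=(\sqrt2\sin2\pi kx_2,\,0)$ and let $k\to\infty$. The first term tends to $\int\sigma\,\partial_1^2G*\sigma$. The second one tends to zero: this is clear if $\sigma$ is a trigonometric polynomial, and the general case follows from the bound $\|\dv(\sigma w)\|_{H^{-1}}\le\sqrt2\|\sigma\|_2$. Exchanging the coordinates gives the limit $\int\sigma\,\partial_2^2G*\sigma$. The sum of the two limits is $-\|\sigma\|_2^2$, so we can fix $w$ with $Q<0$.

Let $g\ge0$ be a smooth function supported in $(0,1)$ with $\int g=1$. Put $h(t)=a\tau g(t/\tau)$ and $s(t)=\int_0^th$. Fix $a>0$ so small that, for every $\tau\le1$ and every smooth solution of \eqref{controlled} with control $\pm h$ and $|\theta|\le A$, the path $\Omega=\theta\pm h\curl w$ is a $\delta$-pseudo-trajectory on $[0,\tau]$.

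Let $\theta^\pm$ be the solutions with initial value $\sigma$ and controls $\pm h$, put $u^\pm=K*\theta^\pm$, and let $\tau\to0$. By \eqref{yud}, $\|\theta^+-\theta^-\|_{H^{-1}}=O(\tau^2)$ on $[0,\tau]$. Furthermore, $\theta^\pm\to\sigma$ in $H^{-1}$, and
$$
\partial_t(\theta^+-\theta^-)=-h\dv\big((\theta^++\theta^-)w\big)-\curl\dv(u^+\otimes u^+-u^-\otimes u^-).
$$
Hence $\tau^{-2}\big(\theta^+-\theta^-+2s(t)\dv(\sigma w)\big)$ tends to zero in the sense of distributions, and therefore weakly in $H^{-1}$, uniformly in $t\in[0,\tau]$. It follows that
$$
E(\theta^+(\tau))+E(\theta^-(\tau))-2E(\sigma)=\int_0^\tau h\,\big(F(\theta^+)-F(\theta^-)\big)\,dt=a^2\tau^4Q+o(\tau^4).
$$
So for small $\tau$ one of the two controls strictly decreases the energy of $\sigma$. By \eqref{yud}, the same control applied to $\theta_n$ with large $n$ gives an accessible function with energy less than $E(\sigma)$. This is a contradiction.
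\end{proof}

\subsection{Laminarization}

By a {\it shear flow} we mean a smooth vorticity in $X$ which depends only on $x_2$. Shear flows are steady. When the energy is small, it costs little to hold one thin strip at rest, and inside this strip the fluid can be rearranged at will.

\begin{lemma}\label{lem:laminar}
For every smooth $\omega_0\in X$ and $\delta>0$ there is a $C\delta$-pseudo-trajectory from $\omega_0$ to a shear flow.
\end{lemma}

\begin{proof}
Let $A=\max(1,\|\omega_0\|_\infty)$, and choose $h=1/n\le\delta/A$ with an integer $n\ge2$. Consider the strips $S_k=\{kh<x_2<(k+1)h\}$, $0\le k<n$. Put $\chi_0=1$ and $\chi_n=0$. For $0<k<n$ choose a smooth function $\chi_k(x_2)$ with values in $[0,1]$ and compact support in $\{kh<x_2<1\}$, which equals $1$ on this set outside a subset of area $\delta h/A$, and equals $1$ on $\supp\chi_{k+1}$. By Lemma \ref{lem:cool} we may assume that $\|\omega_0\|_{H^{-1}}$ is arbitrarily small. Below $o(1)$ refers to this norm tending to zero, with $A$, $\delta$, and the $\chi_k$ fixed.

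We let $\theta$, with $\theta(0)=\omega_0$, be transported by the field
$$
v=-i\nabla(\chi p+\psi_0),\qquad p=\mathcal G(\chi\theta),
$$
and put $\Omega=\curl v$. Here $\chi(t,x)$ and $\psi_0(t,x)$ are prescribed functions with disjoint supports. Since $\nabla v$ is obtained from $\theta$ by an operator of order zero and the addition of a smooth term, this equation has global smooth solutions, by the same proof as for the Euler equation \cite{MB}. Initially $\chi=1$ and $\psi_0=0$, so that $\Omega=\theta$.

At the beginning of stage $k=0,\dots,n-1$ we have $\chi=\chi_k$ and $\|\chi_k\theta\|_{H^{-1}}=o(1)$, while $\psi_0$ is a function of $x_2$ supported in $S_0\cup\dots\cup S_{k-1}$. The stage consists of three steps.

\begin{enumerate}[label=\roman*)]
\item During a unit time interval deform $\chi$ linearly from $\chi_k$ to $\chi_{k+1}$. Throughout this step $\chi$ is $\chi_k$ times a smooth function, and $\partial_t(\chi_k\theta)=\chi_k\dv(\theta\, i\nabla(\chi p))$. By Gronwall's inequality $\|\chi_k\theta\|_{H^{-1}}$ remains $o(1)$. At the end $\|\chi_{k+1}\theta\|_{H^{-1}}=o(1)$, the fluid in $S_k$ is at rest, and $|\int_{S_k}\theta|\le2\delta h$.

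\item Rearrange $\theta|_{S_k}$ into a function of $x_2$ symmetric about the middle of $S_k$, subtract its mean, and approximate the result by a smooth symmetric function $\lambda_k(x_2)$ with zero mean and compact support in $S_k$. By Lemma \ref{lem:rearr} there is an isotopy supported in $S_k$ after which
\begin{equation}\label{stripclose}
\|\theta-\lambda_k\|_{L^1(S_k)}\le3\delta h .
\end{equation}
Perform it by adding to $\psi_0$ a stream function which vanishes at the initial and final moments. We do this so slowly that the contributions of this function to $\|\Omega\|_1$ and $\|D_t\Omega\|_1$ are at most $\delta$.

\item By symmetry, $\lambda_k=-\psi_k''$ for a function $\psi_k(x_2)$ with compact support in $S_k$. During a unit time interval add $\psi_k$ to $\psi_0$, linearly in time. From now on the flow in $S_k$ is horizontal, so \eqref{stripclose} persists.
\end{enumerate}

In steps ii) and iii) the function $\chi$ is fixed and $v$ is tangent to the levels of $\chi p$. Hence
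$$
\frac d{dt}\|\chi\theta\|^2_{H^{-1}}=2\int\theta\,v\cdot\nabla(\chi p)=0,
$$
however long these steps take, and we can go on to the next stage. After the last stage $\Omega=\sum\lambda_k$ is a shear flow.

It remains to check Definition \ref{def:pseudo}. We have
$$
\Omega=\chi^2\theta+R-\Delta\psi_0,\qquad R=-\chi\Pi(\chi\theta)-2\nabla\chi\cdot\nabla p-p\,\Delta\chi .
$$
At all times $\chi\theta$ and $\partial_t(\chi\theta)$ are $o(1)$ in $H^{-1}$, and $\|v\|_{L^2(\supp\chi)}=o(1)$. Therefore $R$ and $\partial_tR$ are $o(1)$ in $L^2$. Since $\nabla R$ is bounded in $L^2$, we get $\|R\|_1+\|D_tR\|_1=o(1)$. Next, $D_t(\chi^2\theta)=\theta\,\partial_t\chi^2+\theta\,v\cdot\nabla\chi^2$. The first term is bounded by $2A$ and vanishes outside a set of area $h+\delta h/A$, and the second one is $o(1)$ in $L^1$. Finally, $\|\lambda_k\|_1\le Ah+3\delta h\le4\delta$. Thus $\|D_t\Omega\|_1\le C\delta$.

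The contribution of the completed strips to $\|\Omega-\theta\|_1$ is at most $3\delta$, by \eqref{stripclose}. The current strip contributes at most $C\delta$, and the remaining ones at most $\delta h+o(1)$.
\end{proof}

\subsection{Sorting of shear flows}

\begin{lemma}\label{lem:sort}
Any two shear flows with $\|\Omega_0^*-\Omega_1^*\|_1\le\delta$ are joined by a $C\delta$-pseudo-trajectory.
\end{lemma}

\begin{proof}
Let $A\ge1$ bound both functions. Divide the torus into $n\ge4$ horizontal strips of equal width $h\le\delta/A$, so thin that the averages of $\Omega_0$ and $\Omega_1$ over the strips approximate these functions within $\delta$ in $L^1$. Let $f$ be the step function which approximates $\Omega_0$. Some permutation of the strips carries $f$ to a function within $4\delta$ of $\Omega_1$. Write this permutation as a product of transpositions of adjacent strips.

We perform the transpositions one by one. Let $S$ be the union of the two strips in question. First deform $\Omega$ linearly, in unit time, to a shear flow which vanishes on $S$ and is within $C\delta$ of the current step function. During this deformation $\|D_t\Omega\|_1=\|\partial_t\Omega\|_1\le C\delta$, and the flow preserves all functions of $x_2$. Now $S$ moves by a rigid horizontal translation. In the frame moving with $S$, add a slow isotopy supported in $S$ which exchanges the two values of the step function, up to an arbitrarily small error in $L^1$ (Lemma \ref{lem:rearr}). After the last transposition deform $\Omega$ linearly to $\Omega_1$.

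We can arrange that the errors of all transpositions add up to less than $\delta$. Then both $\Omega$ and the frozen vorticity stay within $C\delta$ of the current step function at all times.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:join}]
Apply Lemma \ref{lem:laminar} to $\omega_0$ and to $-\omega_1$, and reverse the second path. We obtain $C\delta$-pseudo-trajectories from $\omega_0$ to a shear flow $\Omega_0$, and from a shear flow $\Omega_1$ to $\omega_1$. Since frozen vorticities keep their distribution, $\|\Omega_0^*-\Omega_1^*\|_1\le C\delta$. Join $\Omega_0$ to $\Omega_1$ by Lemma \ref{lem:sort}. The duration can be increased arbitrarily by waiting at the steady flow $\Omega_0$.
\end{proof}

\section{Shadowing of pseudo-trajectories}\label{sect:shadow}

\subsection{Point vortices in a continuous background}

We use the vortex-wave system of Marchioro and Pulvirenti \cite{MP91}, with forces applied to the vortices. Fix nonzero strengths $\kappa_1,\dots,\kappa_N$. A {\it state} $(\theta,z)$ consists of a smooth function $\theta$ on $\T$, with arbitrary mean, and of distinct points $z_1,\dots,z_N$ lying outside $\supp\nabla\theta$. Put
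$$
U(x)=K*\theta(x)+\sum_k\kappa_kK(x-z_k),\qquad V_j=K*\theta(z_j)+\sum_{k\ne j}\kappa_kK(z_j-z_k).
$$

\begin{definition}
A {\it motion with forces} $f_j(t)$ is a path of states satisfying
\begin{equation}\label{motion}
\partial_t\theta+U\cdot\nabla\theta=0,\qquad\dot z_j=V_j+if_j/\kappa_j .
\end{equation}
A motion is {\it free} if all forces vanish.
\end{definition}

Free motions preserve the energy
$$
H(\theta,z)=\frac12\int\theta\,G*\theta+\sum_j\kappa_j\,G*\theta(z_j)+\sum_{j<k}\kappa_j\kappa_k\,G(z_j-z_k).
$$
For free motions in the plane the next two lemmas go back to \cite{MP91, MP93, LM}. We give proofs in the form we need.

\begin{lemma}\label{lem:exist}
Consider the transport equation in \eqref{motion} together with a law $\dot z=Z(t,z,a)$, where $a_j=K*\theta(z_j)$ and $Z$ is smooth on the set where the points $z_j\in\T$ are distinct. Every initial state gives a unique solution. It depends continuously on the initial positions, and it exists as long as the distances between the vortices are bounded away from zero.
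\end{lemma}

\begin{proof}
Let $\varrho(t)$ be the distance from the vortices to $\supp\nabla\theta$. While $\varrho>\varrho_0$, the transport equation does not change if we replace $K(x-z_j)$ by a smooth divergence-free field which coincides with it for $|x-z_j|>\varrho_0$. The result is the Euler equation coupled through smooth terms to an ordinary differential equation, and the classical theory \cite{MB} applies. So it suffices to bound $\varrho$ from below on a bounded time interval on which the vortices are separated.

Let $x(t)$ be a fluid particle in $\supp\nabla\theta$ close to $z_j$, and put $y=x-z_j$, $b_j=V_j-\dot z_j$. Then $b_j$ is bounded and
$$
\dot y=\kappa_jK_0(y)+b_j+O(|y|\log(1/|y|)).
$$
Moreover, $\dot b_j=O(1/\varrho)$, because
$$
\dot a_k=\int\nabla K(z_k-x)\,(\dot z_k-U(x))\,(\theta(x)-\theta(z_k))\,dx
$$
and the integrand vanishes for $|x-z_k|<\varrho$. Consider $L=\log|y|-\frac{2\pi}{\kappa_j}(ib_j)\cdot y$. The terms of order $1/|y|$ in its derivative cancel, and $\dot L=O(\log(1/|y|)+|y|/\varrho)$. When $\varrho$ is small, the minimum $L_0$ of $L$ over all $j$ and all such particles is attained at $|y|\le2\varrho$. Hence $\dot L_0\ge-C'|L_0|$, and $L_0$ stays finite.
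\end{proof}

\begin{lemma}\label{lem:smooth}
Let $(\theta,z)$ be a free motion on $[0,T]$, and let $\eta>0$. There is a smooth solution of the Euler equation such that
$\|\omega(t)-\theta(t)\|_1\le2\sum|\kappa_j|+|\Pi\theta|+\eta$ on $[0,T]$.
\end{lemma}

\begin{proof}
Take the solution $\omega=\theta^r+\sum\kappa_j\rho_j-\mathrm{const}$, where all terms are transported by $u=K*\omega$, $\theta^r(0)=\theta(0)$, and $\rho_j(0)\le Cr^{-2}$ is a smooth probability density supported within distance $r$ of $z_j(0)$. It suffices to show that $\theta^r\to\theta$ in $L^4$, uniformly in time, as $r\to0$. In this proof constants depend on the given motion.

Let $0<\sigma<1/10$ be such that each $z_j$ stays at distance at least $4\sigma$ from the other vortices and from $\supp\nabla\theta$. Consider a time interval $[0,t_0]$ on which each $\rho_j$ is supported within distance $\sigma$ of $z_j$. Put
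$$
Y^2=\|\theta^r-\theta\|_4^2+\sum_j\int|x-z_j|^2\rho_j .
$$
On $\supp\nabla\theta$ we have $|u-U|\le CY$. For $y=x-z_j$ with $|y|\le\sigma$ we have
$$
u(x)-\dot z_j=\kappa_jK_0*\rho_j(x)+F_j,\qquad|F_j|\le L(|y|+Y),
$$
with a constant $L$. The term $K_0*\rho_j$ does not change the second moment of $\rho_j$. So $\frac d{dt}Y^2\le CY^2$, and $Y\le Cr$.

It remains to show that the supports cannot reach the distance $\sigma$. Let $m(s)$ be the supremum over $t\le t_0$ of the mass of $\rho_j$ in the region $|y|\ge se^{Lt}$. Then $m(s)\le C_sr^2$. Take $\varphi=\chi(|y|e^{-Lt}/s)$, where $\chi$ is smooth and non-decreasing, $\chi=0$ on $[0,\frac12]$, and $\chi=1$ on $[1,\infty)$. The terms $\partial_t\varphi$ and $F_j\cdot\nabla\varphi$ together contribute at most $C_sr\,m(s/4)$ to $\frac d{dt}\int\varphi\rho_j$. To estimate the term with $K_0*\rho_j$, split $\rho_j$ along the circle $|y|=se^{Lt}/4$. On $\supp\nabla\varphi$ the radial velocity created by the inner part is at most $C_s\int|y|\rho_j\le C_sr$. The interaction of the outer part with itself is at most $C_sm(s/4)^2$ after symmetrization, since $K_0(y-y')\cdot(\nabla\varphi(y)-\nabla\varphi(y'))$ is bounded. Thus $m(s)\le C_sr\,m(s/4)$ for small $r$. Applying this twice, we get $m(s)\le C_sr^4$.

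A mass $m$ with density at most $Cr^{-2}$ creates a velocity at most $C\sqrt m/r$. Therefore the radial velocity of any particle with $2se^{Lt}\le|y|\le\sigma$ is at most $L|y|+C_sr$. For small $r$ the support of $\rho_j$ then stays in the disk $|y|\le3se^{Lt}$. Choosing $s$ with $3se^{LT}<\sigma$, we conclude by continuity that one can take $t_0=T$.
\end{proof}

\subsection{From pseudo-trajectories to motions with forces}

\begin{proposition}\label{prop:discrete}
Let $\Omega$ be a smooth $\delta$-pseudo-trajectory on $[0,T]$. There is a motion $(\theta^\circ,z^\circ)$ on $[0,T]$, with continuous forces and arbitrarily small $\max|\kappa_j|$, such that for all $t$
$$
\|\theta^\circ-\Omega\|_1\le2\delta,\qquad\sum|\kappa_j|\le4\delta,\qquad\sum|f_j|\le C\delta,\qquad\sum f_j=0 ,
$$
where $C$ is an absolute constant.
\end{proposition}

\begin{proof}
Let $\theta$ be the frozen vorticity and $\zeta=\Omega-\theta$. Put $\rho=\sqrt{\zeta^2+\delta^2}+c_0(t)$, where $c_0(t)\ge2\delta$ is chosen so that $\int\rho=4\delta$, and let
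$$
\rho_\pm=\tfrac12\big(\rho\pm(\zeta+\delta)\big),\qquad J_\pm=\nabla G*D_t\rho_\pm,\qquad b_\pm=v+J_\pm/\rho_\pm .
$$
The densities $\rho_\pm$ are positive, have constant masses, and are uniform at $t=0$. We have $\|D_t\rho_\pm\|_1\le2\delta$, so that $\|J_\pm\|_1\le C\delta$. Also $\int J_\pm=0$ and $\partial_t\rho_\pm+\dv(\rho_\pm b_\pm)=0$.

Divide the mass of $\rho_+$ equally among the points of a square lattice with step $1/n$, and move these points by the field $b_+$. Do the same for $\rho_-$ with step $n^{-4}$ and the field $b_-$, and give these points negative strengths. Discard the negative points which at some time come within distance $n^{-3}$ of a positive one. Their initial positions lie within $O(n^{-3})$ of $n^2$ curves of bounded length, so the discarded mass is $O(1/n)$. Let $p_j(t)$ be the remaining paths and $\kappa_j$ their strengths.

As $n\to\infty$, the measures $\mu=\sum\kappa_j\delta_{p_j}$ converge weakly to $\zeta+\delta$, and $|\mu|$ to $\rho$, uniformly in $t$. The flows of $b_\pm$ are bi-Lipschitz, so points of the same sign stay at distances at least a constant times the step of their lattice. Consequently the sum of $|\kappa_j\kappa_k|/|p_j-p_k|$ over the pairs with $|p_j-p_k|<\eta$ is $O(\eta)$, uniformly in $n$ and $t$. It follows that, uniformly in $t$,
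\begin{equation}\label{quadrature}
\|K*\mu-K*\zeta\|_1\to0,\qquad
\sum_j|\kappa_j|\,\Big|\sum_{k\ne j}\kappa_kK(p_j-p_k)-K*\zeta(p_j)\Big|\to0 .
\end{equation}

Let $\theta^\circ(0)$ be a smooth function, bounded by $\|\theta\|_\infty$, which is constant near each $p_j(0)$ and is within $1/n$ of $\theta(0)$ in $L^1$. We put $z_j^\circ=p_j+c(t)$, where the common shift is determined by $c(0)=0$ and
\begin{equation}\label{shift}
\Big(\sum\kappa_j\Big)\dot c=\sum\kappa_j\big(K*\theta^\circ(z_j^\circ)-\dot p_j\big).
\end{equation}
Note that $\sum\kappa_j\to\delta\neq0$. The vortices never collide, so by Lemma \ref{lem:exist} this defines a motion on $[0,T]$, with forces $f_j=-i\kappa_j(\dot z_j^\circ-V_j)$. Since $K$ is odd, \eqref{shift} means exactly that $\sum f_j=0$.

We have
$$
\sum\kappa_j\dot p_j\to\int(\rho_+b_+-\rho_-b_-)=\int(\zeta+\delta)\,v=\int(\zeta+\delta)\,K*\theta .
$$
The fields $K*\theta^\circ$ are equicontinuous, so in \eqref{shift} the measure $\mu$ can be replaced by $\zeta+\delta$ with an error $o(1)$. Therefore, with a constant $C'$ independent of $n$,
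$$
|\dot c|\le C'\big(\|\theta^\circ-\theta\|_1+|c|\big)+o(1).
$$
By \eqref{quadrature}, the same bound holds for $\frac d{dt}\|\theta^\circ-\theta\|_1\le\|\nabla\theta\|_\infty\|U-v\|_1$. By Gronwall's inequality, $c$, $\dot c$, and $\|\theta^\circ-\theta\|_1$ tend to zero uniformly in $t$. Then $K*\theta^\circ\to K*\theta$ uniformly, and \eqref{quadrature} gives
$\sum|f_j|\le\|J_+\|_1+\|J_-\|_1+o(1)$.
\end{proof}

Next we decompose the forces into repulsions along straight segments. Lift the paths $z_j^\circ$ to the plane. An {\it edge} $e$ is a triple $(j,k,\nu)$ with $j\ne k$ and $\nu\in\Z^2$. It stands for the segment from $z_j$ to $z_k+\nu$, and we denote its length by $\ell_e(z)$. An edge is {\it $\sigma$-clear} if $\ell_e\ge\sigma$ and all lifts of vortices other than its endpoints are at distance at least $\sigma$ from it.

\begin{lemma}\label{lem:edges}
Let $\beta=C_1\delta$, where $C_1$ is a sufficiently large absolute constant. There are finitely many continuous functions $w_e(t)\ge0$ and a number $\sigma>0$ with the following properties. The function $P(t,z)=\sum_ew_e(t)\ell_e(z)$ satisfies
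$$
P(t,z^\circ(t))=1,\qquad\beta\,\nabla_jP(t,z^\circ(t))=f_j(t).
$$
For every $t$, the edges with $w_e(t)>0$ are $\sigma$-clear at $z^\circ(t)$ and form a connected graph on all the vortices.
\end{lemma}

\begin{proof}
Fix $t_0$. For each $j\ne1$ join $z_1^\circ$ to three lifts of $z_j^\circ$ by vectors lying within distance $1$ of $10$, $10e^{2\pi i/3}$, and $10e^{-2\pi i/3}$. The gradients of the three lengths with respect to $z_j$ are the unit vectors in these directions. A positive combination of them vanishes, and $f_j/\beta$ is a nonnegative combination whose coefficients are at most $C|f_j|/\beta$. This gives the required forces at all $j\ne1$, and then also at $j=1$, because $\sum f_j=0$. For large $C_1$ the resulting value of $P$ is less than $1$. Adding the vanishing combinations, we make all weights positive and $P=1$.

Now cut the segments at all lifts of vortices which lie on them. At $z^\circ(t_0)$ this changes neither $P$ nor its gradient. The endpoints of each piece belong to different vortices, because a line containing two lifts of one vortex projects to a closed geodesic through both $z_1^\circ$ and $z_j^\circ$. So we obtain a connected graph of unobstructed edges with positive weights. The linear map taking the weights to $(P,\nabla P)$ is onto the space $\R\times\{F\in\C^N:\sum F_j=0\}$. Hence for $t$ near $t_0$ the same edges work, with positive weights depending continuously on $t$. It remains to use a finite partition of unity on $[0,T]$.
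\end{proof}

\subsection{Scattering of a dipole}

Consider three point vortices in the plane: a dipole with strengths $\pm\Gamma$ at the points $m\pm iq$, and a {\it target} with strength $\eps\Gamma$ at the point $m+q\xi$. This is a case of the classical three-vortex problem \cite{Aref}. Use the time $\tau$ defined by $d\tau=\Gamma\,dt/(4\pi|q|^2)$. By the formula for $K_0$, the velocities of the two vortices of the dipole are $q\,(1-2i\eps/(\bar\xi\pm i))$, and the velocity of the target is $4q/(\bar\xi^2+1)$. Hence, with $\xi=\xi_1+i\xi_2$,
\begin{equation}\label{three}
\xi'=-1+\frac{4(1+\eps\xi_2)}{\bar\xi^2+1},\qquad
\frac{q'}q=\frac{2i\eps}{\bar\xi^2+1},\qquad
\frac{m'}q=1-\frac{2i\eps\bar\xi}{\bar\xi^2+1}.
\end{equation}
Far from the target the dipole moves in the direction of $q$. The next lemma says that even a very weak target can turn it by any angle.

\begin{lemma}\label{lem:scatter}
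There is $\eps_0>0$ such that for $0<|\eps|\le\eps_0$ and $R\ge3$ one can find an interval $[b_1,b_2]\subset(0,1)$ with the following properties. For $b\in[b_1,b_2]$ the solution of \eqref{three} with $\xi(0)=R+ib$ reaches the line $\xi_1=-R$ in finite time, transversally and at the point $-R+ib$. The increments of $\arg q$ along the solutions with $b=b_1$ and $b=b_2$ differ by at least $4\pi$.
\end{lemma}

\begin{proof}
The equation for $\xi$ leaves the real axis invariant and has hyperbolic saddles at $\pm\sqrt3$. The point $R$ lies on the stable manifold of $\sqrt3$. For $\eps=0$ the equation has the first integral $\xi_2+2\log\big(|\xi-i|/|\xi+i|\big)$. Its zero level consists of the real axis and the oval
$$
\xi_1^2=2\xi_2\coth(\xi_2/2)-1-\xi_2^2 .
$$
So the upper unstable separatrix of $\sqrt3$ runs along the oval and crosses the imaginary axis transversally. This crossing persists for small $\eps$.

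For small $b>0$ the solution starting at $R+ib$ follows the real axis to the saddle, and then follows this separatrix to the imaginary axis. The equation is invariant under $\xi\mapsto-\bar\xi$, $\tau\mapsto-\tau$. Hence the solution continues as its own mirror image and arrives at $-R+ib$. As $b\to0$, the time it spends in fixed small neighborhoods of the saddles tends to infinity, while the remaining time stays bounded. At both saddles $(\arg q)'=\eps/2$. So the increment of $\arg q$ is unbounded.
\end{proof}

\subsection{The dipole as a source of forces}

Let $\beta$ be as in Lemma \ref{lem:edges}, and put $\Gamma=\sqrt{2\pi\beta}$. Fix a motion $(\theta^\circ,z^\circ)$ from Proposition \ref{prop:discrete} with $|\kappa_j|\le\eps_0\Gamma$, as well as the weights $w_e$ and the number $\sigma$ from Lemma \ref{lem:edges}. In this subsection constants may depend on these data, and $o(1)$ refers to a parameter $d\to0$.

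Add to the initial state $(\theta^\circ(0),z^\circ(0))$ two vortices with strengths $\pm\Gamma$ at the points $m\pm iq$, where
$$
m=z_1^\circ(0)+d^{1/3}e^{i\varphi},\qquad q=d\,e^{i\varphi},\qquad\varphi\in[0,3\pi].
$$
For small $d$ this is again a state. Consider its {\it free} motion, and denote it by $(\theta,z,m,q)$. The symbols $V_j$ and $H$ refer to $(\theta,z)$, with the dipole omitted.

\begin{proposition}\label{prop:dipole}
For every small $d$ there are $\varphi$ and an increasing continuous function $t(s)$ on $[0,T]$, $t(0)=0$, such that the free motion exists on $[0,t(T)]$ and, uniformly in $s$,
$$
|t(s)-s|+\|\theta(t(s))-\theta^\circ(s)\|_4=o(1).
$$
\end{proposition}

We find $\varphi$ by the method of nested intervals.

\begin{definition}
A {\it fan at $z_j$} is a compact interval $I\subset[0,3\pi]$ together with a continuous function on it, called the {\it launch time}, such that the following holds. For each $\varphi\in I$ the motion exists up to the launch time. At that time $|m-z_j|=d^{1/3}$, and the angle between $q$ and $m-z_j$ is at most $\pi/4$. A continuous branch of $\arg q$ at the launch time takes values differing by at least $3\pi$ at the ends of $I$.
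\end{definition}

For example, $[0,3\pi]$ with launch time $0$ is a fan at $z_1$. At a launch from $z_j$ we denote by $\hat z$ the configuration $z$ with $z_j$ replaced by $z_j+2i\Gamma q/\kappa_j$.

\begin{lemma}\label{lem:flight}
There is $\sigma_1>0$ such that for every $C_2$ and all sufficiently small $d$ the following is true. Let $w_e(s)>0$, where the edge $e$ joins $z_j$ and $z_k$. Let $I$ be a fan at $z_j$ such that at the launch $|z-z^\circ(s)|\le\sigma_1$ and $d/C_2\le|q|\le C_2d$ for all $\varphi\in I$. Then a subinterval of $I$ is a fan at $z_k$ with later launch times. Between the two launches $|q|$ changes by at most a bounded factor, $z$ moves by $O(d)$, and
\begin{equation}\label{flight}
\Delta t=\frac{4\pi|q|}\Gamma\,\ell_e+o(d),\qquad
\Delta\hat z_l=\int V_l\,dt+\frac{2i\Gamma|q|}{\kappa_l}\,\nabla_l\ell_e+o(d)
\end{equation}
for all $l$. Here $q$ and $\ell_e$ are evaluated at the first launch, and the errors are uniform.
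\end{lemma}

\begin{proof}
Choose $\eta$ small compared with $\sigma$, then $R$ large compared with $1/\eta$, and $\sigma_1$ small compared with $\eta\sigma$. Work in the plane, and take the far endpoint $z_k$ of $e$ as the target: $z_k=m+q\xi$, $\eps=\kappa_k/\Gamma$. Let $D$ be the distance from $m$ to the nearest lift of a vortex other than the target.

Subtract from the velocity field the three terms with the kernel $K_0$ which come from the dipole and the target. Near the dipole the remainder is $O(1/D)$, and its values at $m\pm iq$ differ by $O(d/D^2+d\log(1/d))$. Therefore, as long as $|q|$ is comparable to $d$, $|\xi|=O(1/d)$, $D\ge d^{1/3}/2$, and $z$ is close to $z^\circ(s)$, equations \eqref{three} hold with the errors
\begin{equation}\label{errors}
o(1)\ \text{ for }\xi'\text{ and }m'/q,\qquad O(d^2/D^2+d^2\log(1/d))\ \text{ for }q'/q .
\end{equation}
Under the same conditions $\dot z_l=V_l+O(d/D^2)$ for $l\ne k$. The singular interactions of the three vortices do not change their impulse $\kappa_kz_k+2i\Gamma q$, so
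\begin{equation}\label{impulse}
\frac d{dt}(\kappa_kz_k+2i\Gamma q)=\kappa_kV_k+O(d/D^2+d\log(1/d)).
\end{equation}
In the three stages below the total time $\tau$ is $O(1/d)$, and $D$ is at least a constant times $\min(d^{1/3}+d\tau,\,\sigma)$. Then the error in $q'/q$ integrates to $O(d^{2/3})$, and the errors in $\dot z_l$ and in \eqref{impulse} integrate to $o(d)$. All these conditions propagate by continuity, because the estimates obtained below improve on them.

\smallskip
{\it Approach.} Let $\alpha$ be the direction of $e$ at $z^\circ(s)$. Pass to a subinterval on which $\arg q$ at the launch stays in $[\alpha-\eta,\alpha+\eta]$ modulo $2\pi$, and takes the two extreme values at the ends. Initially $\xi_1$ is positive and of order $1/d$. While $\xi_1\ge R$, formulas \eqref{three} and \eqref{errors} give
$$
\xi'=-1+O(1/R)+o(1),\qquad m'/q=1+O(1/R)+o(1),
$$
and the total relative change of $q$ is $O(1/R)+o(1)$. The constants in $O(1/R)$ are absolute. So the dipole recedes from $z_j$ almost along a straight line, stays within $\sigma/2$ of the edge, and reaches $\xi_1=R$ transversally. For the two ends of the interval the values of $\xi_2$ at that moment have opposite signs and are of order $\eta/d$, by the choice of $R$ and $\sigma_1$. Hence there is a smaller subinterval on which this value stays in the interval $[b_1,b_2]$ of Lemma \ref{lem:scatter}, and equals $b_1$ and $b_2$ at the ends.

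\smallskip
{\it Scattering.} The solutions in Lemma \ref{lem:scatter} form a compact family on bounded intervals of $\tau$, and the errors \eqref{errors} tend to zero. So the actual solutions avoid collisions and reach $\xi_1=-R$ transversally, with $\xi_2$ bounded. The increments of $\log q$ differ from those in the lemma by $o(1)$.

\smallskip
{\it Departure.} For $\xi_1\le-R$ the estimates of the first stage apply again. The dipole recedes from $z_k$ and crosses the circle $|m-z_k|=d^{1/3}$ transversally, with $q$ almost parallel to $m-z_k$. We take this moment as the new launch time. It is continuous in $\varphi$, since all crossings are transversal. The values of $\arg q$ at the ends of the interval differ by at least $4\pi-2\eta-O(1/R)-o(1)\ge3\pi$. Thus we have a fan at $z_k$.

\smallskip
It remains to prove \eqref{flight}. Until the dipole comes within $d^{1/3}$ of the target, $|\xi|$ is at least a constant times $d^{-2/3}$. During this time $q$ is constant up to a factor $1+o(1)$, and $\dot m=(1+o(1))\,\Gamma/(4\pi\bar q)$. The dipole starts within $d^{1/3}$ of one end of the edge and arrives within $d^{1/3}$ of the other. Hence this part takes the time $4\pi|q|\ell_e/\Gamma+o(d)$, and at the first launch
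$$
q=|q|\nabla_k\ell_e+o(d)=-|q|\nabla_j\ell_e+o(d).
$$
The rest takes the time $O(d^{4/3})$. By \eqref{impulse} and the equations for $z_l$, the difference $\Delta\hat z_l-\int V_l\,dt$ equals $2i\Gamma q/\kappa_k$ for $l=k$, equals $-2i\Gamma q/\kappa_j$ for $l=j$, and vanishes otherwise, all up to $o(d)$. This proves \eqref{flight}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dipole}]
Decrease $\sigma_1$ so that $2\sigma_1$ is less than the distance from the points $z_j^\circ(s)$ to each other and to $\supp\nabla\theta^\circ(s)$. Write $H^\circ(s)=H(\theta^\circ(s),z^\circ(s))$.

At a launch with $q=O(d)$, the interaction energy of the dipole with the rest of the fluid is $o(1)$. Its internal energy is $\beta\log|q|+\mathrm{const}+o(1)$. Conservation of the total energy gives
\begin{equation}\label{size}
|q|=d\,\exp\Big(\frac{H^\circ(0)-H(\theta,z)}\beta\Big)(1+o(1)).
\end{equation}
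Since $\theta$ is uniformly bounded, so is $H(\theta,z)$ while $z$ is within $\sigma_1$ of the reference path. Thus \eqref{size} restores the hypothesis of Lemma \ref{lem:flight} on $|q|$ after every flight, with the same $C_2$.

Divide $[0,T]$ into intervals $J_n=[s_n,s_{n+1}]$ of equal length $h$ comparable to $\sqrt d$. Suppose that we have a fan at $z_1$, with launch time $t_n$, on which $|z(t_n)-z^\circ(s_n)|\le\sigma_1/2$. This is true for $n=0$. Put
$$
q_n=d\,\exp\Big(\frac{H^\circ(0)-H^\circ(s_n)}\beta\Big),\qquad
N_e=\Big\lceil\frac{\Gamma}{8\pi q_n}\int_{J_n}w_e\,ds\Big\rceil .
$$
The edges with $N_e>0$ form a connected graph. So there is a closed walk from $z_1$ which passes along each edge $e$ exactly $2N_e$ times. It consists of $O(h/d)$ flights, and each of them moves $z$ by $O(d)$. Hence Lemma \ref{lem:flight} applies to all of them in turn, and gives a smaller fan at $z_1$, with launch time $t_{n+1}=t_n+O(h)$.

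Let $t(s)$ be the piecewise linear function with $t(s_n)=t_n$, and put
$$
\vartheta(s)=\theta(t(s))-\theta^\circ(s),\qquad Y(s)=|z(t(s))-z^\circ(s)|+\|\vartheta(s)\|_4 .
$$
The total velocity is bounded in $L^1$ and $\theta$ is bounded. Therefore $G*\theta$ and $K*\theta$ change uniformly by $o(1)$ during one walk, and so do $H$ and $V_l$. These two quantities differ from their values at $(\theta^\circ(s),z^\circ(s))$ by $O(Y(s))$. By \eqref{size}, for $s\in J_n$ all flights of the walk have $|q|/q_n=1+O(Y(s))+o(1)$. Now sum \eqref{flight} over the walk, and use $\beta=\Gamma^2/2\pi$ and Lemma \ref{lem:edges}. We obtain
\begin{gather}
t'(s)=1+O(Y(s))+o(1),\label{clock}\\
\hat z_l(t_{n+1})-\hat z_l(t_n)=\int_{J_n}\big(V_l(\theta^\circ,z^\circ)+if_l/\kappa_l+O(Y)+o(1)\big)\,ds .\notag
\end{gather}
The first two terms of the integrand add up to $\dot z_l^\circ$. Hence
\begin{equation}\label{zerror}
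|z(t(s))-z^\circ(s)|\le C\int_0^sY+o(1).
\end{equation}

Let $U$ and $U^\circ$ be the total velocity fields of the two motions. Then
$$
\partial_s\vartheta+t'\,U\cdot\nabla\vartheta=-(t'\,U-U^\circ)\cdot\nabla\theta^\circ .
$$
The field of the dipole is $O(d\log(1/d))$ in $L^1$. Apart from this field, $t'U-U^\circ$ is $O(Y)+o(1)$ on $\supp\nabla\theta^\circ$, because this set is away from the points $z_j$ and $z_j^\circ$. Since $\vartheta$ is bounded, we get
$$
\frac d{ds}\|\vartheta\|_4^4\le CY^4+o(1).
$$
Together with \eqref{zerror} this gives $Y(s)^4\le C\int_0^sY^4+o(1)$. So $Y=o(1)$ on $[0,s_{n+1}]$, uniformly in $n$ and in the points $\varphi$ of the current fan. For small $d$ the inductive hypothesis is thus reproduced, and the construction continues up to $s=T$. Any $\varphi$ in the last fan has the required properties, by \eqref{clock}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shadow}]
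By Remark \ref{rem:operations} we may assume that $\Omega$ is smooth. Propositions \ref{prop:discrete} and \ref{prop:dipole} give a free motion in which the absolute values of the strengths add up to at most $4\delta+2\Gamma\le C\sqrt\delta$, and $\|\theta(t(s))-\Omega(s)\|_1\le3\delta$. In particular, $|\Pi\theta|\le3\delta$. Put $\lambda=t(T)/T=1+o(1)$. Replacing $\theta(t)$ by $\lambda\theta(\lambda t)$, $z(t)$ by $z(\lambda t)$, and each strength $\kappa$ by $\lambda\kappa$, we get a free motion on $[0,T]$ with $\|\theta(t)-\Omega(t)\|_1\le4\delta$, if $d$ is small. It remains to apply Lemma \ref{lem:smooth}.
\end{proof}

\section{Generic trajectories of the 2D Euler equation}\label{sect:generic}

\begin{theorem}\label{thm:mixing}
Let $\omega_0,\omega_1\in X$. If $\omega_1\in\Rear(\omega_0)$, then for every $\eps>0$ and every sufficiently large $T$ there is a smooth solution of the Euler equation with
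$$
\|\omega(0)-\omega_0\|_1<\eps,\qquad\|\omega(T)-\omega_1\|_1<\eps .
$$
If $\omega_1\notin\Rear(\omega_0)$, then for small $\eps$ there is no such solution for any $T$.
\end{theorem}

\begin{proof}
Approximate $\omega_0$ and $\omega_1$ within $\delta/2$ by smooth functions in $X$. Join these by Theorem \ref{thm:join}, and shadow the resulting path by Theorem \ref{thm:shadow}. The error is at most $C\sqrt\delta$. Conversely, $\omega(0)^*=\omega(T)^*$ for every smooth solution, which forces $\|\omega_0^*-\omega_1^*\|_1<2\eps$.
\end{proof}

\begin{corollary}\label{cor:integrals}
Let $I$ be a functional on smooth vorticities which is continuous in the $L^1$ norm and non-decreasing along smooth solutions. Then $I$ depends only on the distribution of vorticity. In particular, every $L^1$-continuous first integral of the Euler equation is a Casimir.
\end{corollary}

\begin{proof}
If $\omega_0$ and $\omega_1$ are smooth rearrangements of each other, Theorem \ref{thm:mixing} gives both $I(\omega_0)\le I(\omega_1)$ and the opposite inequality.
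\end{proof}

The Baire category argument below follows the one used by Lions \cite{Lions} and Galeati \cite{Gal} to prove generic well-posedness for velocities in $L^2$.

\begin{theorem}\label{thm:generic}
There is a residual set in $X$ such that each of its elements $\omega_0$ has the following properties.
\begin{enumerate}[label=\roman*)]
\item There is a curve $\omega\in C(\R;X)$ such that any smooth solutions whose initial data tend to $\omega_0$ in $X$ converge to $\omega$, uniformly on bounded time intervals. This curve solves \eqref{euler} in the renormalized sense: $\partial_tb(\omega)+\dv(u\,b(\omega))=0$ for all bounded Lipschitz functions $b$.
\item The set of limit points of $\omega(t)$ in $X$ as $t\to+\infty$ is $\Rear(\omega_0)$.
\item The trajectory $\{\omega(t):t\ge0\}$ is not precompact in $X$, and $\omega(t_n)$ tends weakly to zero along some sequence $t_n\to+\infty$.
\end{enumerate}
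\end{theorem}

\begin{proof}
Any two smooth solutions $\omega'$ and $\omega''$ satisfy
$$
\Big|\frac d{dt}\|\omega'-\omega''\|_1\Big|\le C\|\nabla\omega''\|_\infty\|\omega'-\omega''\|_1 .
$$
So for every smooth solution $\omega''$, every $T$, and every integer $n\ge1$ there is an open ball in $X$ centered at $\omega''(0)$, of radius at most $1/n$, such that all smooth solutions starting in it stay within $1/n$ of $\omega''$ on $[-T,T]$.

Let $\{\phi_k\}$ be a countable set of area-preserving diffeomorphisms which is dense among all of them in the uniform topology. Let $O_{n,k}$ be the union of the above balls over all $\omega''$ and $T\ge n$ for which
$\|\omega''(T)-\omega''(0)\circ\phi_k\|_1<1/n$. This set is open, and it is dense by Theorem \ref{thm:mixing}. Let $\omega_0\ne0$ belong to all the sets $O_{n,k}$.

Smooth solutions whose initial data tend to $\omega_0$ eventually stay within $2/n$ of each other on $[-n,n]$. So they converge, and the limit $\omega$ does not depend on the approximation. The velocities converge in $L^1$, and the functions $b(\omega)$ converge boundedly in measure. This proves i), and also shows that $\omega(t)\in\Rear(\omega_0)$.

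For all $n$ and $k$ there is $T\ge n$ with $\|\omega(T)-\omega_0\circ\phi_k\|_1\le3/n$. By Lemma \ref{lem:rearr} the functions $\omega_0\circ\phi_k$ are dense in the closed set $\Rear(\omega_0)$, which proves ii). Finally, the functions $\omega_0(nx)$ belong to $\Rear(\omega_0)$, have the same nonzero norm, and tend weakly to zero. This gives iii).
\end{proof}

Theorem \ref{thm:mixing} also has a Lagrangian form. It solves the two-point problem for an ideal fluid (see \cite[Question 1]{DE}) in an approximate sense.

\begin{corollary}\label{cor:lagrange}
Let $\omega_0\in X$, let $\phi$ be an area-preserving diffeomorphism of $\T$, and let $\eps>0$. For every sufficiently large $T$ there is a smooth solution with $\|\omega(0)-\omega_0\|_1<\eps$ whose flow map $\Phi_T$ is within $\eps$ of $\phi$ outside a set of area $\eps$. In particular, time-one maps of smooth Euler flows are dense among area-preserving diffeomorphisms with respect to convergence in measure.
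\end{corollary}

\begin{proof}
Approximate $\omega_0\circ\phi^{-1}$ within $\eps/2$ by a function $g\in X$ which is constant on the squares of a grid of diameter less than $\eps$, and takes different values on different squares. Apply Theorem \ref{thm:mixing} to $g\circ\phi$ and $g$, with accuracy $\eta$. Since $\omega(T)\circ\Phi_T=\omega(0)$, we get $\|g\circ\Phi_T-g\circ\phi\|_1<2\eta$. For small $\eta$ it follows that $\Phi_T(x)$ and $\phi(x)$ lie in the same square outside a set of area $\eps$. The last statement follows by rescaling time.
\end{proof}

\section{Examples and open questions}\label{sect:questions}

\subsection{Generalized enstrophies and stability}

\begin{example}
For a simple Morse vorticity, the Casimirs of \cite{IK} include the moments over the individual edges of its Reeb graph, and smooth solutions preserve all of them. Consider two such vorticities obtained from each other by moving area between two branches of the graph at the same vorticity levels. They lie on different coadjoint orbits, but have the same total enstrophies. By Theorem \ref{thm:mixing}, smooth trajectories join their arbitrarily small $L^1$-neighborhoods. So in this norm only the total enstrophies restrict the dynamics.
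\end{example}

\begin{example}
No nonzero smooth steady flow on $\T$ is Lyapunov stable in the $L^1$ norm of vorticity, even up to translations. Indeed, apply Theorem \ref{thm:mixing} with $\omega_1(x)=\omega_0(nx)$. For large $n$ this function stays at a definite distance from all translates of $\omega_0$. This contrasts with the $L^1$ stability of monotone circular vortices in a disk \cite{MP85}, which comes from the angular momentum.
\end{example}

On the round sphere, too, the angular momentum is continuous in $L^1$, and it is not a Casimir.

\begin{problem}
Extend Theorem \ref{thm:mixing} to other closed surfaces and to planar domains. Are there any obstructions besides the Casimirs and the momenta of Killing fields?
\end{problem}

\subsection{The energy}

Formula \eqref{size} shows what happens to the energy. When the large-scale flow loses an amount $\Delta H$, the dipole expands by the factor $e^{\Delta H/\beta}$. The radius of the vortex cores is chosen last, and we have no useful bound on it. This is why the method gives no control of the energy of the perturbation.

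\begin{problem}
Suppose that $\omega_0$ and $\omega_1$ have the same distribution and the same finite energy. Does Theorem \ref{thm:mixing} hold in the norm $\|\omega\|_1+\|u\|_2$?
\end{problem}

In $L^p$ with $p>1$ one has to take into account the stable local extrema of the energy on $\Rear(\omega_0)$, so even transitivity on common levels of the energy and the Casimirs is in doubt. The loss of compactness, however, is expected to persist.

\begin{problem}
Is the trajectory of a generic vorticity in $L^p$ non-precompact for some $p>1$?
\end{problem}

\begin{thebibliography}{99}
\addcontentsline{toc}{section}{References}

\bibitem{AS} T. Alazard and A. R. Said. Generic small-scale creation in the two-dimensional Euler equation. Preprint, 2026.

\bibitem{Aref} H. Aref. Motion of three vortices. {\it Phys. Fluids}, 22:393--400, 1979.

\bibitem{Arn} V. Arnold. Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits. {\it Ann. Inst. Fourier}, 16:319--361, 1966.

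\bibitem{BM} J. Bedrossian and N. Masmoudi. Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations. {\it Publ. Math. IH\'ES}, 122:195--300, 2015.

\bibitem{BBC} A. Bohun, F. Bouchut, and G. Crippa. Lagrangian solutions to the 2D Euler system with $L^1$ vorticity and infinite energy. {\it Nonlinear Anal.}, 132:160--172, 2016.

\bibitem{BG} Y. Brenier and W. Gangbo. $L^p$ approximation of maps by diffeomorphisms. {\it Calc. Var. Partial Differential Equations}, 16:147--164, 2003.

\bibitem{BCK} E. Bru\`e, M. Colombo, and A. Kumar. Flexibility of two-dimensional Euler flows with integrable vorticity. arXiv:2408.07934.

\bibitem{DD} M. Dolce and T. D. Drivas. On maximally mixed equilibria of two-dimensional perfect fluids. arXiv:2204.03587.

\bibitem{DG} J. Dorsz and O. Glass. Exact controllability of the vortex system by means of a single vortex. arXiv:2209.06483.

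\bibitem{DE} T. D. Drivas and T. M. Elgindi. Singularity formation in the incompressible Euler equation in finite and infinite time. arXiv:2203.17221.

\bibitem{DEJ} T. D. Drivas, T. M. Elgindi, and I.-J. Jeong. Twisting in Hamiltonian flows and perfect fluids. {\it Invent. Math.}, 238:331--370, 2024.

\bibitem{Elg} T. M. Elgindi. Dynamics of ideal fluid flows. arXiv:2511.16254.

\bibitem{EMS} T. M. Elgindi, R. W. Murray, and A. R. Said. On the long-time behavior of scale-invariant solutions of the 2d Euler equations. Preprint, 2022.

\bibitem{Gal} L. Galeati. The 2D Euler equations are well-posed for generic initial data in $L^2$. arXiv:2604.14100.

\bibitem{IK} A. Izosimov and B. Khesin. Classification of Casimirs in 2D hydrodynamics. {\it Mosc. Math. J.}, 17:699--716, 2017.

\bibitem{IKM} A. Izosimov, B. Khesin, and M. Mousavi. Coadjoint orbits of symplectic diffeomorphisms of surfaces and ideal hydrodynamics. {\it Ann. Inst. Fourier}, 66:2385--2433, 2016.

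\bibitem{Kh} B. Khesin. The Euler non-mixing made easy. arXiv:2402.08836.

\bibitem{KKP} B. Khesin, S. Kuksin, and D. Peralta-Salas. KAM theory and the 3D Euler equation. {\it Adv. Math.}, 267:498--522, 2014.

\bibitem{LM} C. Lacave and E. Miot. Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex. {\it SIAM J. Math. Anal.}, 41:1138--1163, 2009.

\bibitem{Lions} P.-L. Lions. {\it Mathematical Topics in Fluid Mechanics, Vol. 1}. Oxford University Press, 1996.

\bibitem{MB} A. Majda and A. Bertozzi. {\it Vorticity and Incompressible Flow}. Cambridge University Press, 2002.

\bibitem{MP85} C. Marchioro and M. Pulvirenti. Some considerations on the nonlinear stability of stationary planar Euler flows. {\it Comm. Math. Phys.}, 100:343--354, 1985.

\bibitem{MP91} C. Marchioro and M. Pulvirenti. On the vortex-wave system. In {\it Mechanics, Analysis and Geometry: 200 Years after Lagrange}, pages 79--95. North-Holland, 1991.

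\bibitem{MP93} C. Marchioro and M. Pulvirenti. Vortices and localization in Euler flows. {\it Comm. Math. Phys.}, 154:49--61, 1993.

\bibitem{Mil} J. Miller. Statistical mechanics of Euler equations in two dimensions. {\it Phys. Rev. Lett.}, 65:2137--2140, 1990.

\bibitem{Nad} N. Nadirashvili. Wandering solutions of the two-dimensional Euler equation. {\it Funct. Anal. Appl.}, 25:220--221, 1991.

\bibitem{RS} R. Robert and J. Sommeria. Statistical equilibrium states for two-dimensional flows. {\it J. Fluid Mech.}, 229:291--310, 1991.

\bibitem{Shn99} A. Shnirelman. On the $L^2$-instability and $L^2$-controllability of steady flows of an ideal incompressible fluid. {\it Journ\'ees \'Equations aux d\'eriv\'ees partielles}, 1999. arXiv:math/0003233.

\bibitem{Shn13} A. Shnirelman. On the long time behavior of fluid flows. {\it Procedia IUTAM}, 7:151--160, 2013.

\bibitem{Sv} V. \v Sver\'ak. {\it Selected Topics in Fluid Mechanics}. Course notes, University of Minnesota, 2011--2012.

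\bibitem{VCY} G. K. Vallis, G. F. Carnevale, and W. R. Young. Extremal energy properties and construction of stable solutions of the Euler equations. {\it J. Fluid Mech.}, 207:133--152, 1989.

\bibitem{Yud} V. I. Yudovich. Non-stationary flows of an ideal incompressible fluid. {\it Zh. Vychisl. Mat. Mat. Fiz.}, 3:1032--1066, 1963.

\end{thebibliography}
\end{document}
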